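# Holmgren's uniqueness theorem for differential operators with hidden symmetries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unique continuation across noncharacteristic hypersurfaces for operators with smooth coefficients that need not be analytic in any variable. For a second-order operator with real principal symbol it suffices to have one symmetry operator, of any positive order, whose principal symbol is real and has no zeros on the characteristic set. We also treat operators of higher order, degenerate symmetries, and logarithmic stability. As an application we obtain the timelike tube theorem on smooth warped cosmological spacetimes. The proofs rest on a weighted estimate for the heat flow generated by the symmetry.

**Keywords** Unique continuation · Holmgren's theorem · symmetry operators · Killing tensors · timelike tube theorem

## 1. Introduction. Main results

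Unique continuation for wave equations is a basic tool in control theory, inverse problems, and quantum field theory in curved spacetime. By Holmgren's theorem it holds across every noncharacteristic hypersurface if the coefficients are analytic. For smooth coefficients, the theorems of Calderón [3] and Hörmander [7, Ch. 28] require simple characteristics or pseudoconvexity. In two or more space dimensions these conditions exclude even timelike hyperplanes.

Following work of Robbiano [14] and Hörmander [8], Tataru [18] proved that Holmgren's conclusion holds for wave operators with time-independent coefficients. The general theorem of Robbiano and Zuily, Hörmander, and Tataru [15, 9, 19] allows coefficients that are analytic in some of the variables. Its quantitative form is due to Laurent and Léautaud [10]; see [11] for a survey. Without analyticity the conclusion can fail. There are counterexamples with smooth complex potentials [1], with smooth real potentials [12], and with potentials in every Gevrey class of index greater than one [6].

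The problem is therefore to find a structural condition that can replace analyticity. In control theory it appears as the question of Bardos, Lebeau, and Rauch [2, p. 1029] whether a given time-dependent equation has invisible solutions. In quantum field theory it appears as the question of Strohmaier and Witten [17] whether the timelike tube theorem holds on non-analytic spacetimes. As far as we know, in two or more space dimensions continuation across all timelike hypersurfaces has been proved only for operators that are partially analytic in suitable coordinates.

In this paper we show that a *hidden symmetry* is such a condition. Time independence means that the operator commutes with a vector field. We replace this vector field by a differential operator of arbitrary order, such as Carter's operator $\nabla_aK^{ab}\nabla_b$ associated with a Killing tensor [4].

Let $\Omega\subset\mathbb R^n$ be an open neighborhood of $0$. Our operators act on $\mathbb C^N$-valued functions. They have $C^\infty$ matrix coefficients and scalar principal symbols, taken with respect to $D=-i\partial$. Let $P$ have order $k\ge1$ and principal symbol $p$. A differential operator $Q$ is a *symmetry* of $P$ if
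$$PQ=Q'P$$
for some differential operator $Q'$.

Let $\psi\in C^2(\Omega)$ be real, with $\psi(0)=0$ and $\nu:=d\psi(0)\ne0$, and set $\Omega_+=\{\psi>0\}$. We say that *unique continuation holds at $0$* if every distribution $u$ with $Pu=0$ in $\Omega$ and $u=0$ in $\Omega_+$ vanishes near $0$. Consider the condition
$$\xi\in\mathbb R^n,\quad p(0,\xi+i\nu)=0\quad\Longrightarrow\quad \nu\cdot\partial_\xi p(0,\xi+i\nu)\ne0. \tag{1.1}$$
It says that the non-real roots of $z\mapsto p(0,\xi+z\nu)$ are simple. In contrast to Calderón's theorem, the real roots are unrestricted. Taking $\xi=0$ shows that (1.1) implies $p(0,\nu)\neq0$. If $k=2$ and $p$ is real, the two conditions are equivalent, because $\operatorname{Im}\,\nu\cdot\partial_\xi p(0,\xi+i\nu)=2p(0,\nu)$.

**Theorem 1.1.** *Assume (1.1). Let $Q_1,\dots,Q_J$ be symmetries of $P$ of positive orders, with real principal symbols $q_j$, such that*
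$$p(0,\xi)=q_1(0,\xi)=\dots=q_J(0,\xi)=0,\quad \xi\in\mathbb R^n\qquad\Longrightarrow\qquad\xi=0.$$
*Then unique continuation holds at $0$. In particular, if $k=2$ and $p$ is real, it holds whenever the hypersurface is noncharacteristic at $0$.*

The next theorem allows the symbol of the symmetry to have zeros. By a *diffusion operator* we mean an operator
$$-\sum K^{jl}\partial_j\partial_l+\sum b^j\partial_j+c$$
with real scalar $K^{jl}$ and $b^j$ and a symmetric matrix $(K^{jl})\ge0$. We write $H_pf=\{p,f\}=\partial_\xi p\cdot\partial_xf-\partial_xp\cdot\partial_\xi f$.

**Theorem 1.2.** *Let $k=2$, let $p$ be real, and let $p(0,\nu)\ne0$. Suppose that $PQ=Q'P$ for diffusion operators $Q$ and $Q'$, and let $q=\sum K^{jl}\xi_j\xi_l$ be the principal symbol of $Q$. Assume that at $x=0$*
$$\xi\ne0,\quad p=H_p\psi=q=0\quad\Longrightarrow\quad H_p^2\psi>0. \tag{1.2}$$
*Then unique continuation holds at $0$.*

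For $Q=0$ this is Hörmander's theorem for noncharacteristic hypersurfaces. If the coefficients do not depend on $x_1,\dots,x_d$ and $Q=-\partial_1^2-\dots-\partial_d^2$, it is Tataru's theorem. Both of our results are stable.

**Theorem 1.3.** *Under the assumptions of Theorem 1.1 let $0<\alpha<1$, and under those of Theorem 1.2 let $\alpha=1/2$. There are a neighborhood $\Omega_0$ of $0$ and a constant $C$ such that*
$$\|u\|_{L^2(\Omega_0)}\le Ce^{C\tau}\big(\|Pu\|_{L^2(\Omega)}+\|u\|_{L^2(\Omega_+)}\big)+C\tau^{-\alpha}\|u\|_{H^1(\Omega)}$$
*for all $\tau\ge1$ and all $u\in H^1(\Omega)$ with $Pu\in L^2(\Omega)$.*

We turn to global consequences. Let $\mathcal O$ be an open subset of a smooth Lorentzian manifold $(\mathcal M,g)$. Consider families $\gamma_s$, $0\le s\le1$, of timelike curves with common endpoints, continuous in the $C^1$ topology, with $\gamma_0\subset\mathcal O$. The union of all curves in such families is an open set $\mathcal O_T\supset\mathcal O$, called the *timelike envelope* of $\mathcal O$.

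**Corollary 1.4.** *Let $P$ have principal symbol $g^{-1}(\xi,\xi)$. Suppose that near every point $P$ has a symmetry of positive order whose principal symbol is real and does not vanish on nonzero null covectors. Then every distributional solution of $Pu=0$ that vanishes in $\mathcal O$ vanishes in $\mathcal O_T$.*

*If moreover $\mathcal M$ is globally hyperbolic and $P$ is a real Klein–Gordon operator, then $\mathcal O$ and $\mathcal O_T$ have the same von Neumann algebra in every quasi-free state whose two-point function is a distribution.*

The hypothesis holds for the Klein–Gordon operator on every spacetime $-dt^2+\sum a_j(t)^2g_j$, with arbitrary smooth scale factors and arbitrary smooth Riemannian metrics $g_j$. It also holds for Stäckel metrics that depend on arbitrary smooth functions of each coordinate (Section 2.3). This answers the question of [17] for these classes. The partially analytic case was treated in [16]. We do not decide the question for a general smooth metric.

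**Corollary 1.5.** *Let $(\mathcal M_0,g_0)$ be a connected Riemannian manifold and let $\omega\subset\mathcal M_0$ be open and nonempty. Let $c>0$, $b$, $W$ be smooth on $[0,T]$, and let $V$ be smooth on $\mathcal M_0$. If*
$$u_{tt}+b(t)u_t+W(t)u+c(t)^2\big(-\Delta_{g_0}+V(x)\big)u=0\quad\text{in }(0,T)\times\mathcal M_0$$
*and $u=0$ in $(0,T)\times\omega$, then $u=0$ in the region*
$$\operatorname{dist}(x,\omega)<\min\Big\{\int_0^tc,\ \int_t^Tc\Big\}.$$

Hence on a closed manifold there are no invisible solutions if $\int_0^Tc>2\max_x\operatorname{dist}(x,\omega)$. By finite speed of propagation, invisible solutions exist when this inequality is reversed.

**Remark 1.6.** Neither hypothesis of Theorem 1.1 can be dropped. The elliptic counterexample of Pliś [13] satisfies the second one with $J=0$. The counterexample of [1], regarded as a function of one more space variable $y$, satisfies (1.1) and has the symmetry $-\partial_y^2$.

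The proof has three steps. In Section 2 we combine the symmetries into one operator $L$ of order $m$ and choose a weight $\phi$. In Sections 3 and 4 we deform the solution by the flow $e^{-zL}$ for a time of order $h^{m-1}$. The deformed function tends to $u$ as $h\to0$, but its weighted norm is exponentially small. The reason is a coercivity inequality, proved in Section 5: the conjugated operator $L$ is strictly positive on approximate solutions of the conjugated equation.

Several ingredients are borrowed. For $L=D_t^2$ the flow is the Gaussian regularization of [14, 18], and the idea of using a Carleman inequality only at low frequencies is Tataru's [18]. The convexified weight comes from [7], and the conjugation of a semigroup by exponential weights is Davies's method [5]. The new point is to apply the flow before the weight and to conclude with Gronwall's inequality. No formula for the commutator of the flow with the weight is then needed, which is why $L$ can be so general.

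## 2. Reduction to one symmetry. Examples

### 2.1. The operator $L$

**Lemma 2.1.** *Under the assumptions of Theorem 1.1 there are operators $L$ and $L'$ of arbitrarily large even order $m$, defined near $0$, such that $PL=L'P$. They have the same principal symbol $\ell$, which is positive for $\xi\ne0$.*

**Proof.** The symmetries form an algebra. It contains $RP$ for every $R$, since $P(RP)=(PR)P$. Let $m_j$ be the order of $Q_j$, and let $m$ be a common multiple of $2k$ and all $2m_j$. Then
$$L=(P^*P)^{m/2k}+\sum_jQ_j^{m/m_j}$$
is a symmetry. Its principal symbol $\ell=|p|^{m/k}+\sum q_j^{m/m_j}$ is positive for $\xi\neq0$ at $x=0$, hence also nearby. Since $p(x,\nu)\ne0$ near $0$, comparison of principal symbols in $PL=L'P$ shows that $L'$ has order $m$ and principal symbol $\ell$. ∎

Under the assumptions of Theorem 1.2 we put $L=Q$, $L'=Q'$, $m=2$, and $\ell=q$.

We next extend the operators to $\mathbb R^n$. Write $B_r=\{|x|<r\}$, and take a cutoff $0\le\chi_0\le1$ with small support that equals $1$ on a ball $B_{r_0}$. Replace $P$ by $\chi_0P$. Replace $L$ by $\chi_0L+(1-\chi_0)(-\Delta)^{m/2}$ in the first case and by $\chi_0L$ in the second, and treat $L'$ in the same way. All coefficients now belong to $C_b^\infty(\mathbb R^n)$, the space of functions with bounded derivatives of all orders, and
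$$R:=L'P-PL\quad\text{vanishes in }B_{r_0}. \tag{2.1}$$
We are in one of two cases:

- **(E)** $L$ and $L'$ have a real principal symbol $\ell\ge c|\xi|^m$, and (1.1) holds.
- **(D)** $L$ and $L'$ are diffusion operators, and $p$, $\psi$ satisfy the assumptions of Theorem 1.2.

### 2.2. The weight and the norms

Let $\psi_1$ be the second-order Taylor polynomial of $\psi$ at $0$ minus $2\eta|x|^2$, where $\eta>0$. In case (D) we take $\eta$ so small that (1.2) remains true for $\psi_1$. For a large constant $M$, to be fixed in Section 5, put
$$\phi=\chi_0\Big(\psi_1+\frac M2\psi_1^2\Big).$$
Near $0$ we have $\psi_1\le\psi-\eta|x|^2$ and $\psi_1\ge-1/M$. Therefore, for small $r$,
$$\phi(x)\le-\frac\eta2|x|^2\quad\text{on }\overline{B_r}\setminus\Omega_+. \tag{2.2}$$

For $0<h\le1$ set $\Lambda=\langle hD\rangle$, where $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$, and
$$(v,w)_s=(\Lambda^sv,\Lambda^sw)_{L^2},\qquad \|v\|_s=\|\Lambda^sv\|_{L^2}.$$
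The index $s$ is always an integer. The usual Sobolev norms are written $\|\cdot\|_{H^s}$. Constants do not depend on $h$.

If $A$ has order at most $j$ and $\varphi\in C_b^\infty$ is real, we write
$$A_\varphi=h^je^{\varphi/h}Ae^{-\varphi/h}.$$
If $a$ is the principal symbol of $A$, then $A_\varphi$ has semiclassical principal symbol $a_\varphi(x,\xi)=a(x,\xi+i\varphi'(x))$. By Leibniz's rule and duality, if $\chi\in C_c^\infty$ and $\varphi\le\lambda$ on $\operatorname{supp}\chi$, then
$$\|\chi e^{\varphi/h}v\|_s\le Ce^{\lambda/h}\|v\|_s. \tag{2.3}$$

We use the standard semiclassical calculus [20]. The class $\Psi^j$ consists of the operators whose symbols satisfy $|\partial_x^\alpha\partial_\xi^\beta a|\le C_{\alpha\beta}\langle\xi\rangle^{j-|\beta|}$. Besides boundedness and the composition formula, we need only Gårding's inequality in the following form. Suppose that $E\in\Psi^m$ equals, modulo $h\Psi^m$, the quantization of a scalar symbol $e$ with $\operatorname{Re}e\ge\lambda+c\langle\xi\rangle^m$, where $c>0$ and $\lambda\in\mathbb R$. Then $\operatorname{Re}(Ew,w)_0\ge\lambda\|w\|_0^2$ for small $h$.

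### 2.3. Examples

All functions and metrics in these examples are arbitrary and smooth.

**(a) Multiply warped cosmologies.** Let $g=-dt^2+\sum_ja_j(t)^2g_j$ on $I\times\prod_j\mathcal M_j$. The operator
$$P=-\Box_g+W(t)+\sum_j a_j(t)^{-2}V_j(x_j)$$
commutes with $Q=\sum_j(-\Delta_{g_j}+V_j)$. The symbol of $Q$ vanishes only on multiples of $dt$, and these are not null. Any mass and any coupling to the scalar curvature are included.

**(b) Dirac fields.** On $-dt^2+a(t)^2g_0$, pass to conformal time $\tau$ and rescale the spinor. The Dirac equation with time-dependent mass becomes
$$(\partial_\tau+iH+i\mu(\tau)\beta)u=0,$$
where $H$ is the spatial Dirac operator, $\beta^2=1$, and $\beta H=-H\beta$. Applying $\partial_\tau-iH-i\mu\beta$, we obtain
$$(\partial_\tau^2+H^2+\mu^2+i\mu'\beta)u=0.$$
This operator commutes with $H^2$, so the first part of Corollary 1.4 applies.

**(c) Stäckel metrics.** Let $f_0(x_0)>f_1(x_1)>\dots>f_d(x_d)$ and $\Pi_j=\prod_{l\ne j}|f_j-f_l|$, and set
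$$g=-\Pi_0\,dx_0^2+\sum_{j\ge1}\Pi_j\,dx_j^2.$$
Since $\sqrt{|g|}\,g^{jj}$ does not depend on $x_j$, we have $\Box_g=\sum g^{jj}\partial_j^2$. Put $F_j=\sum_{l\ne j}f_l$ and $Q=-\sum F_jg^{jj}\partial_j^2$. Then
$$[Q,\Box_g]=\sum_{j,l}g^{jj}\big[\partial_j^2,(f_j-f_l)g^{ll}\big]\partial_l^2=0,$$
because $(f_j-f_l)g^{ll}$ does not depend on $x_j$. On nonzero null covectors, $q=\sum_{j\ge1}(f_0-f_j)g^{jj}\xi_j^2>0$.

**(d) A degenerate symmetry.** Let $g=g_B+f^2g_F$ be a warped product with a Lorentzian surface $B$ as base and a Riemannian fiber $F$. Then $Q=-\Delta_{g_F}$ commutes with $\Box_g$. Theorem 1.2 gives unique continuation across every timelike hypersurface that is tangent to neither null direction of $B$.

## 3. Uniqueness in the Cauchy problem

Let $S(z)=e^{-zL}$, $z\ge0$, be the semigroup constructed in Lemma 4.1. The main results follow from the next estimate, which is proved in Section 4.

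**Theorem 3.1.** *In both cases (E) and (D), one can choose $M$ so that the following holds for every sufficiently small $r>0$. For each integer $s$ there are positive constants $\varepsilon_0,h_0,C_0,C$ such that*
$$\big\|e^{\phi/h}S(\varepsilon h^{m-1})u_0\big\|_s\le Ce^{-\varepsilon/h}\big\|e^{\phi/h}u_0\big\|_{s+m+k}+Ce^{C_0\varepsilon/h}\big\|e^{\phi/h}Pu_0\big\|_s \tag{3.1}$$
*for $0<\varepsilon\le\varepsilon_0$, $0<h\le h_0$, and all $u_0\in H^{s+m+k}$ with support in $B_r$.*

Fix $r<r_0$ so that (2.2) and (3.1) hold. Choose $\chi\in C_c^\infty(B_r)$ with $0\le\chi\le1$ and $\chi=1$ near $\overline{B_{r/2}}$, and put $\delta=\eta r^2/16$. By (2.2),
$$\phi\le0\ \text{ on }B_r\setminus\Omega_+,\qquad \phi\le-2\delta\ \text{ on }(B_r\setminus B_{r/2})\setminus\Omega_+. \tag{3.2}$$
Once $s$ has been chosen, we fix $\varepsilon\le\varepsilon_0$ with $(C_0+1)\varepsilon\le\delta$ and write
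$$u_0=\chi u,\qquad u_h=S(\varepsilon h^{m-1})u_0.$$
We also fix a cutoff $\chi_1$ that equals $1$ near $0$ and is supported in $B_{r/2}\cap\{\phi>-\varepsilon/4\}$.

### Proof of Theorems 1.1 and 1.2

Choose $s\le-m-k$ with $u_0\in H^{s+m+k}$. Then $\|u_0\|_{s+m+k}+\|Pu_0\|_s\le Ch^s$.

By (3.2), $\phi\le\varepsilon/4$ near the support of $u_0$, and $\phi\le-3\delta/2$ near the support of $Pu_0=[P,\chi]u$. Hence (2.3) and (3.1) give
$$\|e^{\phi/h}u_h\|_s\le Ch^s\big(e^{-3\varepsilon/(4h)}+e^{(C_0\varepsilon-3\delta/2)/h}\big)\le Ce^{-\varepsilon/(2h)}.$$
Using (2.3) once more, we obtain
$$\|\chi_1u_h\|_{H^s}\le\|\chi_1u_h\|_s\le Ce^{-\varepsilon/(4h)}.$$
On the other hand $m\ge2$, so $\varepsilon h^{m-1}\to0$ and $u_h\to u_0$ in $H^s$ as $h\to0$. Thus $\chi_1u=0$. Both theorems are proved. ∎

### Proof of Theorem 1.3

In case (E) take $m$ so large that $1-1/m\ge\alpha$. Let $s=-m-k$ and $\mathcal D=\|Pu\|_{L^2(\Omega)}+\|u\|_{L^2(\Omega_+)}$.

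Split $u$ into its restrictions to $\Omega_+$ and to the complement, and write $Pu_0=\chi Pu+[P,\chi]u$. By (3.2),
$$\|e^{\phi/h}u_0\|_0\le\|u\|_{L^2}+e^{C/h}\mathcal D,\qquad \|e^{\phi/h}Pu_0\|_s\le Ch^{1-k}e^{-2\delta/h}\|u\|_{L^2}+Ce^{C/h}\mathcal D.$$
Then (3.1) and (2.3) yield
$$\|\chi_1u_h\|_s\le Ce^{-\varepsilon/(2h)}\|u\|_{L^2}+Ce^{C/h}\mathcal D.$$

For $z\le1$, the operator $S(z)-1$ has norm $O(1)$ on $L^2$ and norm $O(z)$ from $H^m$ to $L^2$. By interpolation,
$$\|u_h-u_0\|_{L^2}\le Ch^{1-1/m}\|u\|_{H^1}.$$
Finally, the inequality $1\le C\langle h\xi\rangle^s+|h\xi|$ gives
$$\|\chi_1u\|_{L^2}\le C\|\chi_1u\|_s+Ch\|u\|_{H^1}.$$
These three estimates prove the claim for $\tau=1/h\ge1/h_0$. For bounded $\tau$ it is trivial. ∎

### Proof of Corollaries 1.4 and 1.5

Let $\gamma_s$ be a family as in the definition of $\mathcal O_T$. Suppose that one of its curves meets $Z=\operatorname{supp}u$, and let $s_*>0$ be the first such parameter. Fix a complete Riemannian metric on $\mathcal M$. For $s<s_*$ choose $x_s\in\gamma_s$ and $y_s\in Z$ that realize the distance $d_s>0$ between $\gamma_s$ and $Z$.

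As $s\uparrow s_*$ we have $d_s\to0$. The common endpoints do not lie in $Z$. So for $s$ close to $s_*$ the point $x_s$ is not an endpoint, and the minimizing geodesic from $x_s$ to $y_s$ is orthogonal to $\gamma_s$. The function
$$\psi_s=d_s^2-\operatorname{dist}(\cdot,x_s)^2$$
is then smooth near $y_s$, and $u=0$ where $\psi_s>0$.

Along a subsequence, the normalized covectors $d\psi_s(y_s)$ converge to a nonzero covector that annihilates a tangent vector of $\gamma_{s_*}$. That vector is timelike, so the limit is spacelike. Hence $d\psi_s(y_s)$ is not null for some $s$. Theorem 1.1 gives $y_s\notin Z$, a contradiction.

For the second statement we argue as in [16]. Let $\mathsf k$ be the one-particle map of the state. It is continuous on real test functions and satisfies $\mathsf kP=0$. The algebra of $\mathcal O$ depends only on the closure of the real subspace $\mathsf kC_c^\infty(\mathcal O)$. If $\Phi$ is real-orthogonal to this subspace, then $f\mapsto\operatorname{Re}\langle\Phi,\mathsf kf\rangle$ is a solution that vanishes in $\mathcal O$, hence in $\mathcal O_T$. So $\mathsf kC_c^\infty(\mathcal O)$ and $\mathsf kC_c^\infty(\mathcal O_T)$ have the same closure. Corollary 1.4 is proved.

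In Corollary 1.5 take $g=-dt^2+c^{-2}g_0$ and $Q=-\Delta_{g_0}+V$. Let $(t,x)$ lie in the stated region, with $x\notin\omega$. Choose a unit-speed curve $y:[0,d]\to\mathcal M_0$ from a point of $\omega$ to $x$, with $d<\min\{\int_0^tc,\int_t^Tc\}$. There is $f\in C_c^\infty(0,T)$ with $0\le f\le d$, $f(t)=d$, and $|f'|<c$. The curves
$$\gamma_s(t')=\big(t',y(sf(t'))\big),$$
restricted to a compact subinterval of $(0,T)$ containing $\operatorname{supp}f$, show that $(t,x)$ belongs to the timelike envelope of $(0,T)\times\omega$. ∎

## 4. Weighted estimates for the flow generated by the symmetry

### 4.1. A bound for arbitrary weights

**Lemma 4.1.** *Let $A$ be $L$ or $L'$. Then $-A$ generates a strongly continuous semigroup on every $H^s$. For each real $\varphi\in C_b^\infty$ and each $s$ there is a constant $C$ such that, for small $h$, the solutions of $h\partial_\sigma w+h^mAw=f$ satisfy*
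$$\|e^{\varphi/h}w(\sigma)\|_s\le e^{C\sigma/h}\Big(\|e^{\varphi/h}w(0)\|_s+\frac1h\int_0^\sigma\|e^{\varphi/h}f\|_s\,d\sigma'\Big). \tag{4.1}$$

**Proof.** We first show that
$$\operatorname{Re}(A_\varphi v,v)_s\ge-C\|v\|_s^2. \tag{4.2}$$
In case (E) this is Gårding's inequality for $\Lambda^sA_\varphi\Lambda^{-s}$, since $\operatorname{Re}\ell_\varphi\ge c\langle\xi\rangle^m-C$.

In case (D) write $A_\varphi=A_2+A_1+A_0$. Here $A_2=-h^2\sum\partial_jK^{jl}\partial_l$ is symmetric and nonnegative, $A_1$ is $h$ times a real vector field, and $A_0$ is a multiplication operator. The coefficients of the vector field and of $A_0$ are bounded in $C_b^\infty$. The symmetric part of $\Lambda^s(A_1+A_0)\Lambda^{-s}$ is bounded on $L^2$. The symmetric part of $\Lambda^sA_2\Lambda^{-s}$ is
$$A_2+\tfrac12\big[\Lambda^s,[A_2,\Lambda^{-s}]\big],$$
and the double commutator belongs to $h^2\Psi^0$. This proves (4.2).

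The formal adjoint of $A$ is an operator of the same type. So (4.2), with $\varphi=0$ and a fixed $h$, gives energy estimates for both operators in every Sobolev space. The usual duality argument (as in [7, §23.1]) then gives the semigroup. Inequality (4.1) follows from (4.2) by differentiating $\|e^{\varphi/h}w\|_s^2$ for smooth data and passing to the limit. ∎

For the weight $\phi$, inequality (4.2) can be improved. Let $\theta\in C_b^\infty$ be real, with $\theta=0$ on $B_{2r}$ and $\theta=1$ outside $B_{3r}$.

**Theorem 4.2.** *One can choose $M$ so that, for every sufficiently small $r$, every $s$, and small $h$,*
$$\operatorname{Re}(L_\phi v,v)_s\ge\|v\|_s^2-Ch^{-1}\|P_\phi v\|_s^2-C\|\theta v\|_{s+m/2}^2,\qquad v\in H^{s+m+k}. \tag{4.3}$$

This theorem is proved in Section 5.

### 4.2. Proof of Theorem 3.1

Take $M$ and $r$ from Theorem 4.2, with $3r<r_0$. Put
$$U(\sigma)=S(\sigma h^{m-1})u_0,\qquad v=e^{\phi/h}U,$$
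$$N_0=\|e^{\phi/h}u_0\|_{s+m+k},\qquad N_1=\|e^{\phi/h}Pu_0\|_s.$$
Then $h\partial_\sigma U+h^mLU=0$. We estimate the two error terms in (4.3).

Choose a real $\rho\in C_b^\infty$ with $\rho=0$ on $B_r$ and $\rho=1$ outside $B_{2r}$. Since $u_0$ is supported in $B_r$, inequality (4.1) with the weight $\phi+\rho$ gives
$$\|e^{(\phi+\rho)/h}U(\sigma)\|_{s+m+k}\le e^{C_0\sigma/h}N_0.$$
We have $\rho=1$ on the support of $\theta$ and, by (2.1), on the supports of the coefficients of $R$. Therefore
$$\|\theta v\|_{s+m/2}+\|e^{\phi/h}h^{m+k}RU\|_s\le Ce^{(C_0\sigma-1)/h}N_0. \tag{4.4}$$

The symmetry is used at this point. The function $F=h^kPU$ solves
$$h\partial_\sigma F+h^mL'F=h^{m+k}RU,$$
and $e^{\phi/h}F=P_\phi v$. We apply (4.1) to $L'$ with the weight $\phi$ and use (4.4). After enlarging $C_0$, we obtain for $\sigma\le1$
$$\|P_\phi v\|_s\le e^{C_0\sigma/h}\big(h^kN_1+Ch^{-1}e^{(C_0\sigma-1)/h}N_0\big). \tag{4.5}$$

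Let $\varepsilon_0=1/(4C_0+2)$. For $0\le\sigma\le\varepsilon\le\varepsilon_0$ we have $2C_0\sigma-1\le-\varepsilon-1/2$. By (4.4) and (4.5), the sum of the two error terms in (4.3) is at most $\mathcal E^2$, where
$$\mathcal E=C\big(e^{C_0\varepsilon/h}N_1+e^{-\varepsilon/h}N_0\big).$$
Since $h\partial_\sigma v=-L_\phi v$, it follows that
$$\frac h2\frac d{d\sigma}\|v\|_s^2\le-\|v\|_s^2+\mathcal E^2,\qquad0\le\sigma\le\varepsilon.$$
Hence $\|v(\varepsilon)\|_s^2\le e^{-2\varepsilon/h}N_0^2+\mathcal E^2$, which gives (3.1). Theorem 3.1 is proved. ∎

## 5. The coercivity inequality

### 5.1. Reduction to an inequality for symbols

Set
$$b_\phi=\{\operatorname{Re}p_\phi,\operatorname{Im}p_\phi\},\qquad G_0=M\langle\xi\rangle^{-2}|p_\phi|^2+2b_\phi.$$
Write $p^{(j)}=\partial_{\xi_j}p$ and $p_{(j)}=\partial_{x_j}p$, both evaluated at $(x,\xi+i\phi'(x))$. The chain rule gives
$$b_\phi=\sum_{j,l}\phi''_{jl}\,\overline{p^{(j)}}p^{(l)}+\operatorname{Im}\sum_j\overline{p^{(j)}}p_{(j)}.$$
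We have $\phi'(0)=\nu$ and $\phi''(0)=\psi_1''(0)+M\nu\otimes\nu$. Therefore
$$G_0(0,\xi)=2b_{\psi_1}(0,\xi)+M\Big(\langle\xi\rangle^{-2}|p(0,\xi+i\nu)|^2+2\,|\nu\cdot\partial_\xi p(0,\xi+i\nu)|^2\Big), \tag{5.1}$$
where the first term does not depend on $M$.

**Lemma 5.1.** *Let $\kappa(\xi)$ be real. Suppose that $\kappa\in C_c^\infty$ in case (E) and that $\kappa$ is constant in case (D). If, for some $c>0$,*
$$\operatorname{Re}\ell(0,\xi+i\nu)+\kappa(\xi)^2G_0(0,\xi)\ge4+c|\xi|^m,\qquad\xi\in\mathbb R^n, \tag{5.2}$$
*then (4.3) holds for all sufficiently small $r$ and all $s$.*

**Proof.** The symbol $\operatorname{Re}\ell_\phi+\kappa^2G_0$ has order $m$. This is clear in case (E). In case (D), $\operatorname{Re}p_\phi$ has order two and $\operatorname{Im}p_\phi$ has order one, so $G_0$ has order two.

By (5.2), this symbol is at least $3+\frac c2|\xi|^m$ for $x\in B_{3r}$, provided $r$ is small. The restriction on $r$ does not involve $s$. For a large constant $C_1$ and some $c'>0$ we then have, on all of $\mathbb R^{2n}$,
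$$\operatorname{Re}\ell_\phi+\kappa^2G_0+C_1\theta^2\langle\xi\rangle^m\ge2+c'\langle\xi\rangle^m. \tag{5.3}$$

Let $T=\Lambda^sP_\phi\Lambda^{-s}$ and
$$G=MT^*\Lambda^{-2}T+h^{-1}[T^*,T].$$
Since $p$ is scalar, $G$ equals the quantization of $G_0$ modulo $h\Psi^{2k-2}$. From the identity $([T^*,T]w,w)_0=\|Tw\|_0^2-\|T^*w\|_0^2$ we obtain
$$(Gw,w)_0\le2h^{-1}\|Tw\|_0^2\qquad\text{for }h\le1/M. \tag{5.4}$$

Put $\mathcal K=\kappa(hD)$ and
$$E=\Lambda^sL_\phi\Lambda^{-s}+\mathcal KG\mathcal K+C_1\Lambda^{-s}\theta\Lambda^{2s+m}\theta\Lambda^{-s}.$$
Modulo $h\Psi^m$, this operator has a scalar symbol whose real part is the left side of (5.3). Apply Gårding's inequality to $w=\Lambda^sv$ and use (5.4) for $\mathcal Kw$. This gives
$$2\|v\|_s^2\le\operatorname{Re}(L_\phi v,v)_s+2h^{-1}\|T\mathcal Kw\|_0^2+C_1\|\theta v\|_{s+m/2}^2.$$
The commutator $[T,\mathcal K]$ belongs to $h\Psi^0$ in case (E) and vanishes in case (D). Hence
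$$2h^{-1}\|T\mathcal Kw\|_0^2\le Ch^{-1}\|P_\phi v\|_s^2+Ch\|v\|_s^2.$$
For small $h$ the last term is absorbed, and (4.3) follows. ∎

It remains to choose $M$ and $\kappa$ so that (5.2) holds.

### 5.2. Proof of Theorem 4.2. Case (E)

By ellipticity there are $c,\xi_0>0$, independent of $M$, such that
$$\operatorname{Re}\ell(0,\xi+i\nu)\ge4+c|\xi|^m\quad\text{for }|\xi|\ge\xi_0.$$
By (1.1), the coefficient of $M$ in (5.1) is positive for every $\xi$. So we can fix $M$ such that $G_0(0,\xi)>0$ on the compact set $|\xi|\le\xi_0+1$.

Take a cutoff that equals $1$ for $|\xi|\le\xi_0$ and is supported in $|\xi|<\xi_0+1$. If $\kappa$ is a sufficiently large multiple of this cutoff, then (5.2) holds. Lemma 5.1 proves this case. ∎

### 5.3. Proof of Theorem 4.2. Case (D)

Now $p$ is a real quadratic form, so
$$\operatorname{Re}p_\varphi=p(x,\xi)-p(x,\varphi'),\qquad\operatorname{Im}p_\varphi=H_p\varphi.$$
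From here on all symbols are evaluated at $x=0$. We obtain
$$b_{\psi_1}=H_p^2\psi_1+b_0,\qquad|\nu\cdot\partial_\xi p(\xi+i\nu)|^2=(H_p\psi)^2+4p(\nu)^2,$$
where $b_0$ is a constant.

Since $q\ge0$, condition (1.2) for $\psi_1$ and the compactness of the unit sphere give constants $c_2,C_2>0$ such that
$$H_p^2\psi_1+C_2\big(q+(H_p\psi)^2+|\xi|^{-2}p^2\big)\ge c_2|\xi|^2,\qquad\xi\ne0.$$
Moreover, $|p(\xi)|\le|p(\xi+i\nu)|+|p(\nu)|$ implies
$$|\xi|^{-2}p(\xi)^2\le4\langle\xi\rangle^{-2}|p(\xi+i\nu)|^2+C.$$
Thus, for $M\ge8C_2$, formula (5.1) yields
$$\tfrac12G_0\ge c_2|\xi|^2-C_2\,q(\xi)+4Mp(\nu)^2-C_3,$$
with $C_3$ independent of $M$.

We have $\operatorname{Re}\ell(\xi+i\nu)=q(\xi)-q(\nu)$. With $\kappa^2=1/(2C_2)$, the left side of (5.2) is therefore at least
$$\frac{c_2}{C_2}|\xi|^2+\frac{4Mp(\nu)^2-C_3}{C_2}-q(\nu).$$
Since $p(\nu)\ne0$, inequality (5.2) holds for large $M$. Lemma 5.1 proves this case, and the proof of Theorem 4.2 is complete. ∎
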